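\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\negl}{O(K^{-\infty})}

\title{\textbf{The optimal order of the exponents\\ in the steep Nekhoroshev theorem}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how fast the exponents in the Nekhoroshev theorem deteriorate with the steepness indices. For real-analytic Hamiltonians with $n\geq 4$ degrees of freedom and indices at most $\alpha$, where $\alpha$ is large, the best exponent for the time of stability is of order $\alpha^{-\lfloor n/3\rfloor}$, and the best exponent for the radius of confinement is of order $\alpha^{-\lfloor (n+1)/3\rfloor}$. The time exponent of Guzzo, Chierchia and Benettin, which was conjectured to be optimal, is of order $\alpha^{-(n-2)}$. Our first result is a stability theorem, in which conservation of energy removes two out of every three factors from the product of the indices. Then we construct steep polynomials, and analytic perturbations with drifting solutions, which show that all the remaining factors are necessary.
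\end{abstract}

\section{Introduction and results}

Let $h$ be a real-analytic function on a ball of $\R^n$, viewed as an integrable Hamiltonian in action-angle variables. When an analytic perturbation of size $\eps$ is added to $h$, the actions $I$ are no longer constant, but Nekhoroshev (\cite{Nek77}, \cite{Nek79}) proved that along every solution
\[ |I(t)-I(0)|\leq C\eps^b, \qquad |t|\leq C^{-1}\exp(C^{-1}\eps^{-a}), \]
provided $h$ is steep. Roughly speaking, steepness means that the gradient of the restriction of $h$ to an affine subspace of dimension $d$ cannot remain much smaller than $r^{\alpha_d}$ along a curve of diameter $r$. The numbers $\alpha_1,\dots,\alpha_{n-1}\geq 1$ are the steepness indices. The exponents $a$ and $b$ depend only on $n$ and on these indices, and a basic problem of the theory is to find their best values.

In the quasi-convex case all indices are equal to one, and the answer is known. The values $a=b=(2n)^{-1}$ were obtained in \cite{Loc92}, \cite{LN92} and \cite{Pos93}. After a first improvement in \cite{BM11}, it was proved in \cite{ZZ17} that $a$ can be taken arbitrarily close to $(2(n-2))^{-1}$, and the examples of \cite{Bes96}, \cite{Bes97} and \cite{Zha11} show that one cannot do better.

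Much less is known without convexity. Bounemoura and Fischler (\cite{BF13}), who develop the method of periodic approximations in a setting where the frequency is fixed, observe that this method is essentially optimal for convex Hamiltonians, whereas its non-convex versions (\cite{Nie07}, \cite{BN12}) are far from it. For steep Hamiltonians, the best published exponents are those of Guzzo, Chierchia and Benettin (\cite{GCB16}):
\begin{equation}\label{gcb}
a=(2n\alpha_1\cdots\alpha_{n-2})^{-1}, \qquad b=(2n\alpha_1\cdots\alpha_{n-1})^{-1}.
\end{equation}
They conjectured that this value of $a$ is optimal. The product of the indices is already present in the work of Nekhoroshev, and it has a natural explanation. A drift of size $r$ along a resonance of multiplicity $d-1$ changes the frequencies by $r$. Resonances of multiplicity $d$ should therefore be given a width $r$, and they then allow a drift of size $r^{1/\alpha_d}$.

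We will show that such a cascade does take place, but that each of its steps requires exactly three dimensions. Let $a_n(\alpha)$ and $b_n(\alpha)$ be the best exponents valid for all real-analytic steep functions with indices at most $\alpha$ (see \S\ref{s21} for the definition). Our main result, Corollary~\ref{main}, states that for $n\geq 4$ and $\alpha\geq 20n^2$,
\[ a_n(\alpha)\asymp\alpha^{-\lfloor n/3\rfloor}, \qquad b_n(\alpha)\asymp\alpha^{-\lfloor (n+1)/3\rfloor}, \]
with explicit constants depending only on $n$. In particular, the exponents~\eqref{gcb} are not optimal for any $n\geq 4$ when the indices are large. On the other hand, the product of the indices cannot be replaced by their sum, nor by any polynomial whose degree is independent of $n$.

The stability estimate is Theorem~\ref{stab}, proved in \S\ref{sec2}. It comes from two observations, each of which saves one dimension. First, a solution which meets $d-1$ independent resonances does so along a piece of trajectory whose interior meets at most $d-3$ independent ones. Second, along a curve on which the energy is constant, the smallness of $d-1$ components of the gradient in a $d$-dimensional subspace is almost as restrictive as the smallness of all $d$ components.

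The examples are given by Theorem~\ref{instab}, proved in \S\ref{sec3}. They are sums of blocks
\[ pq+\tfrac12w^2+\text{terms of order at least } 2\beta, \]
where $\beta$ is comparable to $\alpha$. The action $p$ can move over a distance $\rho$ at an energy cost of $\rho^{2\beta}$. This motion shifts the frequency associated with $q$ by $\rho$, and so it can bring into exact resonance any harmonic of the previous blocks which is resonant up to $\rho$. The action $w$ supplies the missing energy. Each block thus replaces a width $\rho$ by $\rho^\beta$. In the last block the perturbation turns $p$ into the momentum of a pendulum, and the resulting path in action space is followed by a true solution lying close to the separatrix.

Several of our tools have a long history. Conservation of energy is classical in the convex case (\cite{BG86}). Subanalytic geometry and Yomdin's quantitative Sard theorem (\cite{Yom83}) were brought into Nekhoroshev theory by Niederman (\cite{Nie06}, \cite{Nie07}). We obtain steepness by counting parameters, in the spirit of Nekhoroshev's genericity theorem (see \cite{Bar24}). The widening of resonances by a slowly oscillating frequency is the modulational diffusion of \cite{CLSV85}. The last step is an instance of Arnold's mechanism (\cite{Arn64}), which we study through a separatrix map (see \cite{Tre02}), and we choose the successive jumps as in Blackwell's approachability theorem (\cite{Bla56}).

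\section{Stability of steep Hamiltonians}\label{sec2}

The stability theorem is stated in \S\ref{s21}. In \S\ref{s22} we combine steepness with conservation of energy, and in \S\ref{s23} we describe the resonances met by a solution. The theorem is proved in \S\ref{s24}.

\subsection{The general result}\label{s21}

Let $n\geq 3$ and $\T^n=\R^n/(2\pi\Z)^n$. Norms are Euclidean, and $\pi_\Lambda$ is the orthogonal projection onto a linear subspace $\Lambda$. Let $B\subset\R^n$ be a closed ball centered at the origin, and let $h$ be real-analytic on a neighbourhood of $B$. For $s>0$ and a real-analytic function $f$, we denote by $|f|_s$ the supremum of $|f|$ on the complex $s$-neighbourhood of $\T^n\times B$.

\begin{definition}\label{defsteep}
The function $h$ is steep with indices $\alpha_1,\dots,\alpha_{n-1}\geq 1$ if $\nabla h$ does not vanish on $B$ and there is $c>0$ such that, for any $I\in B$ and any subspace $\Lambda$ of dimension $d\geq1$ orthogonal to $\nabla h(I)$,
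\[ \max_{0\leq r\leq\xi}\ \min_{u\in\Lambda,\,|u|=r}|\pi_\Lambda\nabla h(I+u)|\geq c\,\xi^{\alpha_d}, \qquad 0<\xi\leq c. \]
\end{definition}

\begin{definition}\label{defexp}
Two positive numbers $(a,b)$ are stability exponents for $h$ if for any $s>0$ there is $C>0$ such that, for $\eps$ small enough and $|f|_s\leq\eps$, every solution of $h+f$ with $I(0)\in\frac12B$ satisfies $|I(t)-I(0)|\leq C\eps^b$ for $|t|\leq C^{-1}\exp(C^{-1}\eps^{-a})$.
\end{definition}

Let $a(h)$ and $b(h)$ be the suprema of $a$ and of $b$ over all such pairs. We define $a_n(\alpha)$ and $b_n(\alpha)$ as the infima of $a(h)$ and $b(h)$ over all real-analytic steep functions whose indices are at most $\alpha$.

Given the indices, set $\alpha_0=1$, $P_d=1$ for $d\leq 0$, and
\[ P_d=\max\big(P_{d-1},\,(\alpha_{d-1}+\alpha_d)P_{d-3}\big), \qquad 1\leq d\leq n-1. \]

\begin{theorem}\label{stab}
If $h$ is real-analytic and steep with indices $\alpha_1,\dots,\alpha_{n-1}$, then both
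\[ \left(\frac{1}{3n^3P_{n-2}},\ \frac{1}{3n^3P_{n-2}\,\alpha_{n-1}}\right) \quad\text{and}\quad \left(\frac{1}{12n^3P_{n-1}},\ \frac{1}{4P_{n-1}}\right) \]
are stability exponents for $h$.
\end{theorem}

If all indices are at most $\alpha$, then $P_d\leq(2\alpha)^{\lceil d/3\rceil}$, so that
\begin{equation}\label{boundP}
P_{n-2}\leq(2\alpha)^{\lfloor n/3\rfloor}, \qquad P_{n-1}\leq(2\alpha)^{\lfloor (n+1)/3\rfloor}.
\end{equation}
The factors depending only on $n$ have not been optimized, and~\eqref{gcb} remains better when the indices are close to one. In the rest of this section, $C$ denotes various constants depending only on $h$ and $s$.

\subsection{Nearly critical sets}\label{s22}

We shall use steepness in the following classical form.

\begin{lemma}\label{crit}
Let $Z\subset B$ be a connected subset of an affine subspace parallel to $\Lambda$, with $1\leq d=\dim\Lambda\leq n-1$. If $|\pi_\Lambda\nabla h|\leq\eta$ on $Z$, then $\diam Z\leq C\eta^{1/\alpha_d}$.
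\end{lemma}

\begin{proof}
We may assume that $\eta$ is small. Fix $I\in Z$. As $|\nabla h(I)|\geq C^{-1}$, there is a rotation $O$ with $\|O-\mathrm{Id}\|\leq C\eta$ such that $O\Lambda$ is orthogonal to $\nabla h(I)$. On the connected set $I+O(Z-I)$ we have $|\pi_{O\Lambda}\nabla h|\leq C\eta$, and this set meets every sphere centered at $I$ of radius at most $\frac13\diam Z$. The result follows from Definition~\ref{defsteep}.
\end{proof}

On an energy level, one component of the gradient can be left free. The price is a sum of two indices, and not their product.

\begin{lemma}\label{corank}
Let $\Lambda'\subset\Lambda$ have dimensions $d-1$ and $d$, with $1\leq d\leq n-1$, and let $\Pi$ be an affine subspace parallel to $\Lambda$. For any $E\in\R$ and $\eta>0$, the set
\[ Z=\{I\in\Pi\cap\tfrac78B \; | \; |\pi_{\Lambda'}\nabla h(I)|\leq\eta,\ |h(I)-E|\leq\eta\} \]
is the union of at most $C$ sets of diameter at most $C\eta^{1/(\alpha_{d-1}+\alpha_d)}$.
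\end{lemma}

\begin{proof}
We may assume that $\eta$ is small, and we define $r$ by $r^{\alpha_{d-1}+\alpha_d}=\eta$. Choose orthonormal coordinates adapted to $\Lambda'\subset\Lambda$, and let $x$ be the coordinate along the orthogonal complement of $\Lambda'$ in $\Lambda$. Split $Z$ into three parts according to
\[ |\partial_xh|\leq r^{\alpha_d}, \qquad \partial_xh>r^{\alpha_d}, \qquad \partial_xh<-r^{\alpha_d}. \]
By Lemma~\ref{tame}, with the choice of coordinates included among the parameters, each part has at most $C$ connected components. Those of the first part have diameter at most $Cr$, by Lemma~\ref{crit}.

Let $Z'$ be a component of one of the other two parts. By Lemma~\ref{tame}, two points of $Z'$ are joined in $Z'$ by at most $C$ arcs along which all coordinates are monotone. On such an arc, $\partial_xh\,dx$ has constant sign, so the variation $\Delta x$ of $x$ satisfies
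\[ r^{\alpha_d}|\Delta x|\leq\left|\int\partial_xh\,dx\right|=\left|\int dh-\int\pi_{\Lambda'}\nabla h\cdot dI\right|\leq C\eta. \]
Hence $x$ varies by at most $Cr^{\alpha_{d-1}}$ on $Z'$, which finishes the proof if $d=1$. If $d\geq2$, project $Z'$ onto the affine subspace parallel to $\Lambda'$ through one of its points. The image is connected, and $|\pi_{\Lambda'}\nabla h|\leq Cr^{\alpha_{d-1}}$ on it. By Lemma~\ref{crit} its diameter is at most $Cr$, and so $\diam Z'\leq Cr$.
\end{proof}

\subsection{Resonances along a solution}\label{s23}

The only analytic input is the Normal Form Lemma of P\"oschel (\cite{Pos93}, see also \cite{GCB16}, \S3), of which the following is a weak version.

\begin{lemma}[P\"oschel]\label{nf}
There is $c>0$, depending only on $h$ and $s$, with the following property. Let $K\geq c^{-1}$, $0<\delta\leq1$ and $|f|_s\leq\eps\leq c\delta^2K^{-2}$. Let $\Lambda$ be a subspace spanned by integer vectors, and let $D\subset B$ be a set on which $|k\cdot\nabla h|\geq\delta$ for all $k\in\Z^n\setminus\Lambda$ with $|k|\leq K$. Then there are symplectic coordinates on a neighbourhood of $\T^n\times D$, whose actions differ from the original ones by at most $c^{-1}K\eps\delta^{-1}$, in which $h+f$ becomes $h+g+f_*$ with
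\[ \partial_\theta g\in\Lambda, \qquad |\partial_\theta f_*|\leq c^{-1}\eps e^{-cK}. \]
\end{lemma}

Let $0<a\leq(3n^3P_{n-2})^{-1}$, let $\eps$ be small, and put
\[ K=\eps^{-a}, \qquad \delta=\eps^{1/3}. \]
Fix a solution with $I(0)\in\frac12B$, and let $U_0$ be the largest subinterval of $[-e^{cK},e^{cK}]$ containing $0$ on which $I(t)\in\frac34B$. For an interval $U\subset U_0$, closed or not, we say that $k\in\Z^n$ is resonant on $U$ if $|k|\leq K$ and $|k\cdot\nabla h(I(t))|\leq\delta$ for some $t\in U$. Let $\Lambda(U)$ be the real span of these vectors. Lemma~\ref{nf}, applied with $D=I(U)$, gives
\begin{equation}\label{plane}
\dist\big(I(t)-I(t'),\Lambda(U)\big)\leq\delta, \qquad t,t'\in U.
\end{equation}
Moreover, if $\Lambda$ is spanned by independent vectors $k_1,\dots,k_j$ which are resonant on $U$, then
\begin{equation}\label{grad}
|\pi_\Lambda\nabla h(I(t))|\leq CK^n\big(\delta+\diam I(U)\big), \qquad t\in U.
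\end{equation}
Indeed $|k_i\cdot\nabla h(I(t))|\leq\delta+CK\diam I(U)$, and the basis of $\Lambda$ dual to $k_1,\dots,k_j$ consists of vectors of norm at most $K^{j-1}$, since $|k_1\wedge\dots\wedge k_j|\geq1$.

For $d\in\Z$, let $R_d$ be the least number $R\geq\delta$ such that $\diam I(U)\leq R$ whenever $\dim\Lambda(U)\leq d$. This sequence is non-decreasing, and $R_d=\delta$ for $d\leq0$ by~\eqref{plane}.

\begin{lemma}\label{minimal}
Assume that $\dim\Lambda(U)\geq j$.
\begin{itemize}
\item[(i)] Every $t\in U$ lies in an interval $U'\subset U$ with $\dim\Lambda(U')\geq j$ and $\diam I(U')\leq R_{j-1}$.
\item[(ii)] There is a non-empty interval $U'\subset U$ with $\dim\Lambda(U')\geq j$ and $\diam I(U')\leq R_{j-2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Only finitely many vectors are involved, and each is resonant on a closed set of times. So we may assume that $U$ is compact, and take for $U'=[t_1,t_2]$ a shortest interval with $\dim\Lambda(U')\geq j$, required to contain $t$ in case (i). If $t_1=t_2$ there is nothing to prove.

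In case (i), minimality gives $\dim\Lambda(]t_1,t_2[)\leq j-1$. In case (ii), both $\Lambda([t_1,t_2[)$ and $\Lambda(]t_1,t_2])$ have dimension at most $j-1$, while their sum has dimension at least $j$. Their intersection, which contains $\Lambda(]t_1,t_2[)$, therefore has dimension at most $j-2$. In both cases we conclude by continuity of $I(t)$.
\end{proof}

\subsection{Proof of Theorem~\ref{stab}}\label{s24}

\begin{proof}[Proof of Theorem~\ref{stab}]
We first prove that
\begin{equation}\label{rec}
R_d\leq CK^{n^2}\Big(R_{d-1}+R_{d-3}^{1/(\alpha_{d-1}+\alpha_d)}\Big), \qquad 1\leq d\leq n-1.
\end{equation}
It is enough to bound $\diam I(U)$ when $\Lambda=\Lambda(U)$ has dimension exactly $d$. By~\eqref{plane}, $I(U)$ lies within $\delta$ of an affine subspace $\Pi$ parallel to $\Lambda$.

Given $t\in U$, apply successively the two parts of Lemma~\ref{minimal} with $j=d-1$, and then~\eqref{grad}. We find $t'\in U$, and a hyperplane $\Lambda'$ of $\Lambda$ spanned by integer vectors of norm at most $K$, such that
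\[ |I(t')-I(t)|\leq R_{d-2}, \qquad |\pi_{\Lambda'}\nabla h(I(t'))|\leq CK^nR_{d-3}. \]
By conservation of energy, $|h(I(t'))-h(I(0))|\leq2\eps$. So the projection of $I(t')$ onto $\Pi$ belongs to the set of Lemma~\ref{corank}, with $E=h(I(0))$ and $\eta=CK^nR_{d-3}$. There are at most $CK^{n(n-2)}$ possible hyperplanes $\Lambda'$. Hence $I(U)$ is covered by at most $CK^{n(n-2)}$ balls of radius
\[ C\Big(R_{d-2}+K^nR_{d-3}^{1/(\alpha_{d-1}+\alpha_d)}\Big). \]
Since $I(U)$ is connected, this proves~\eqref{rec}. By induction we get
\begin{equation}\label{Rd}
R_d\leq CK^{dn^2}\delta^{1/P_d}, \qquad 0\leq d\leq n-1.
\end{equation}

By the choice of $a$ we have $\delta^{1/P_{n-2}}\leq K^{-n^3}$, so $K^nR_{n-2}\leq CK^{-1}$. If $\dim\Lambda(U_0)=n$, then Lemma~\ref{minimal}(ii) and~\eqref{grad} give a point where $|\nabla h|\leq CK^{-1}$, which is impossible for small $\eps$. Hence $\dim\Lambda(U_0)\leq n-1$, and $\diam I(U_0)\leq R_{n-1}$.

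We also have $\diam I(U_0)\leq CK^{-1/\alpha_{n-1}}$. This is clear if $\dim\Lambda(U_0)\leq n-2$. Otherwise Lemma~\ref{minimal}(i) and~\eqref{grad} give $|\pi_{\Lambda(U_0)}\nabla h|\leq CK^{-1}$ on $I(U_0)$, and we conclude by~\eqref{plane} and Lemma~\ref{crit}. In particular the solution does not reach the boundary of $\frac34B$, so $U_0=[-e^{cK},e^{cK}]$.

Taking $a=(3n^3P_{n-2})^{-1}$ gives the first pair of exponents. Taking $a=(12n^3P_{n-1})^{-1}$, the estimate~\eqref{Rd} gives $R_{n-1}\leq C\eps^{1/(4P_{n-1})}$, and this is the second pair.
\end{proof}

\section{Optimality of the exponents}\label{sec3}

We state the instability theorem and our main result in \S\ref{s31}. In \S\ref{s32} we construct paths in action space, called channels, which only move in nearly resonant directions. In \S\ref{s33} and \S\ref{s34} we show that any channel is followed by a solution of an analytic perturbation, at the cost of two more degrees of freedom. Steepness is checked in \S\ref{s35}, and the pieces are assembled in \S\ref{s36}.

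\subsection{Main results}\label{s31}

From now on $B$ is the closed unit ball.

\begin{theorem}\label{instab}
Let $n\geq4$ and $\beta\geq3$ be integers, $L=\lfloor n/3\rfloor$ and $L'=\lfloor(n+1)/3\rfloor$. There exist polynomials $h_1$ and $h_2$ on $\R^n$, steep on $B$ with all indices equal to $12\beta+6n^2+6$, with the following properties. For any $s>0$ and $a>0$ there is $C>0$ such that, for all $\eps$ small enough:
\begin{itemize}
\item[(i)] for some $f$ with $|f|_s\leq\eps$, the Hamiltonian $h_1+f$ has a solution, with actions in $\frac12B$ on an interval $[0,t_*]$, such that
\[ |I(t_*)-I(0)|\geq C^{-1}, \qquad t_*\leq\exp\big(C\eps^{-1/\beta^{L}}\big); \]
\item[(ii)] for some $f$ with $|f|_s\leq\eps$, the Hamiltonian $h_2+f$ has a solution, with actions in $\frac12B$ on an interval $[0,t_*]$, such that
\[ |I(t_*)-I(0)|\geq C^{-1}\eps^{1/\beta^{L'}}, \qquad t_*\leq\exp\big(C\eps^{-a}\big). \]
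\end{itemize}
\end{theorem}

Thus $a(h_1)\leq\beta^{-L}$ and $b(h_2)\leq\beta^{-L'}$. If $\alpha\geq20n^2$ and $\beta=\lceil\alpha/20\rceil$, then $12\beta+6n^2+6\leq\alpha$. Together with Theorem~\ref{stab} and~\eqref{boundP}, this gives the following.

\begin{corollary}\label{main}
For $n\geq4$ and $\alpha\geq20n^2$,
\[ \frac{1}{3n^3}\left(\frac{1}{2\alpha}\right)^{\lfloor n/3\rfloor}\leq a_n(\alpha)\leq\left(\frac{20}{\alpha}\right)^{\lfloor n/3\rfloor} \]
and
\[ \frac14\left(\frac{1}{2\alpha}\right)^{\lfloor(n+1)/3\rfloor}\leq b_n(\alpha)\leq\left(\frac{20}{\alpha}\right)^{\lfloor(n+1)/3\rfloor}. \]
\end{corollary}

The powers of $\alpha$ are exact, but the constants in the upper and lower bounds differ by a factor exponential in $n$. The corollary concerns a common bound on the indices, and we do not claim that Theorem~\ref{stab} is sharp for each list $\alpha_1,\dots,\alpha_{n-1}$.

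\subsection{Channels}\label{s32}

We fix $\beta\geq3$. The letter $\Psi$ denotes a polynomial in one variable which vanishes to order at least $2\beta$ at the origin. When it is applied to different variables, as in $\Psi(p)+\Psi(q)$, the polynomials may be different. They are arbitrary for now, and will be chosen in \S\ref{s35}.

Our constructions depend on a large integer $K$, while the integrable Hamiltonians and the constants $C$ do not. Limits are taken as $K\to\infty$. A quantity is $\negl$ if it is $O(K^{-j})$ for every $j$.

\begin{definition}\label{defchannel}
Let $g$ be a polynomial on $\R^N$. A channel of width $\rho=\rho(K)$ for $g$ consists, for each large $K$, of a Lipschitz path $\gamma:[0,\Theta]\to\R^N$ and of sets $\KK_1,\dots,\KK_m\subset K^{-1}\Z^N$, with union $\KK$, such that:
\begin{itemize}
\item[(C1)] $m\geq 1$ is independent of $K$, $\gamma$ and $\KK$ are bounded by $C$, $\rho\to0$, and $\rho^{-1},\Theta\leq K^C$;
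\item[(C2)] almost everywhere, $\gamma'$ lies in the convex hull of $0$ and of the vectors $\pm k$ such that $k\in\KK$ and $|k\cdot\nabla g(\gamma)|\leq\rho$;
\item[(C3)] $\rho^{-1}|(k-k')\cdot\nabla g|\to\infty$, uniformly on $\R^N$ and over distinct $k,k'$ in the same set $\KK_i$;
\item[(C4)] $g\circ\gamma$ is constant.
\end{itemize}
If instead of (C4) the function $g\circ\gamma$ stays within $\rho^2$ of a constant, we speak of an approximate channel. The drift of the channel is $|\gamma(\Theta)-\gamma(0)|$.
\end{definition}

We write $\ee_w$ for the basis vector associated with a coordinate $w$. The next two lemmas extend a channel by adding variables. In both of them the new path stays $o(1)$-close to the old one, and the drift does not decrease.

\begin{lemma}\label{reservoir}
An approximate channel of width $\rho$ for $g(J)$ gives a channel of width $C\rho$ for $g(J)+\frac12w^2+\Psi(w)$.
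\end{lemma}

\begin{proof}
If $|g\circ\gamma-E|\leq\rho^2$, let $w$ be the small positive solution of
\[ \tfrac12w^2+\Psi(w)=E+2\rho^2-g\circ\gamma. \]
Then $w$ and $w+\Psi'(w)$ are comparable to $\rho$. By (C2) we have $|(g\circ\gamma)'|\leq\rho$, hence $|w'|\leq C$. Add the set $\{\ee_w\}$, and run through the path $(\gamma,w)$ more slowly by a constant factor.
\end{proof}

\begin{lemma}\label{amplifier}
A channel of width $\rho$ for $g(J)$ gives a channel of width $C\rho^\beta$ for
\[ g(J)+pq+\tfrac12w^2+\Psi(p)+\Psi(q)+\Psi(w). \]
\end{lemma}

\begin{proof}
By Lemma~\ref{reservoir}, it is enough to find an approximate channel of width $C\rho^\beta$ for $\tilde g=g(J)+pq+\Psi(p)+\Psi(q)$. We use the sets $\ee_q+\KK_i$, $\{\ee_p\}$ and $\{\ee_q\}$, which satisfy (C3).

Cut $[0,\Theta]$ into at most $K^C$ intervals of length at most $\rho^{2\beta}$. By (C2), the increment of $\gamma$ over one of them is a sum $\sum t_kk$ with $\sum|t_k|\leq\rho^{2\beta}$, over vectors $k\in\KK$ such that $|k\cdot\nabla g(\gamma)|\leq\rho$ at some time of the interval. We realize the displacements $t_kk$ one after the other, so that $J$ stays within $C\rho^{2\beta}$ of this piece of $\gamma$. Each displacement starts and ends at $p=q=0$, and consists of four moves:
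\begin{enumerate}
\item move along $\ee_p$ until $p=-k\cdot\nabla g(J)$;
\item move by $t_k(\ee_q+k)$;
\item move along $\ee_p$ until $p=0$;
\item move by $-t_k\ee_q$.
\end{enumerate}
Throughout, $|p|\leq2\rho$ and $|q|\leq\rho^{2\beta}$, so $\tilde g$ stays within $C\rho^{2\beta}$ of the constant $g\circ\gamma$. The derivative of $\tilde g$ in the direction of motion is $q+\Psi'(p)$ in the first and third moves, $p+\Psi'(q)+k\cdot\nabla g(J)$ in the second, and $\Psi'(q)$ in the fourth. In each case it is $O(\rho^{2\beta-1})$, which gives (C2). Finally $\KK$ has at most $CK^N$ elements, so there are at most $K^C$ moves and (C1) holds.
\end{proof}

These lemmas will be applied to three initial channels, all contained in the ball of radius $1/4$.

\medskip
\noindent\textbf{Channel A.} Let $g=z+\Psi(u)$ on $\R^2$, with the sets $\{K^{-1}\ee_u\}$ and $\{K^{-1}\ee_z\}$. The arc $\{g=0,\ 0\leq u\leq1/10\}$, travelled at speed $(2K)^{-1}$, is a channel of width $CK^{-1}$ and drift at least $1/10$.

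\medskip
\noindent\textbf{Channel B.} Let $g=z-uv+\Psi(v-u^2)$ on $\R^3$, and
\[ \KK_1=\{\ee_u+jK^{-1}\ee_z \; | \; 0\leq j\leq K\}, \qquad \KK_2=\{\ee_v+jK^{-1}\ee_z \; | \; 0\leq j\leq K\}. \]
Join the points $(u,v)=K^{-1}(j,\lfloor j^2/K\rfloor)$, for integers $0\leq j\leq K/10$, by a staircase, and lift it to the quadric $z=uv$. Each step lies on a ruling of the quadric whose direction $k$ belongs to $\KK$. As $|v-u^2|\leq2K^{-1}$, we have $g=O(K^{-2\beta})$ and $k\cdot\nabla g=O(K^{1-2\beta})$ along the step. Moreover $|(k-k')\cdot\nabla g|\geq K^{-1}$ in (C3). By Lemma~\ref{reservoir} we obtain a channel in $\R^4$, of width $CK^{-\beta}$ and drift at least $1/20$.

\medskip
\noindent\textbf{Channel C.} Let $g=z+\Psi(u)$, with the single set $\{\ee_u\}$, and let $r$ be a fixed negative power of $K$. The segment $\{z=0,\ 0\leq u\leq r\}$ is an approximate channel of width $Cr^\beta$. By Lemma~\ref{reservoir} we obtain a channel in $\R^3$, of width $Cr^\beta$ and drift at least $r$.

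\medskip
Channels are related to the dynamics by the following result.

\begin{proposition}\label{follow}
Assume that $g$ has a channel $\gamma$ of width $\rho_0$, and let
\[ h=g(J)+pq+\Psi(p)+\Psi(q). \]
For any $s>0$ and all large $K$, there are a perturbation with $|f|_s\leq C\rho_0^\beta$ and a solution of $h+f$, defined on $[0,t_*]$ with $t_*\leq e^{CK}$, along which $p$, $q$ and $\dist(J,\gamma)$ are $o(1)$, and such that
\[ J(0)=\gamma(0), \qquad J(t_*)=\gamma(\Theta)+\negl. \]
\end{proposition}

The proof occupies the next two subsections.

\subsection{The return map}\label{s33}

Let $\nu\in\,]0,1/10[$ and $A\geq1$ be two constants, which will be chosen in this order. Put
\[ \rho=4\nu^{-1}\rho_0, \qquad \kappa=\rho^\beta, \qquad \lambda=K\kappa^{-1}. \]
Then $K\leq\lambda\leq K^C$ and $\rho\sqrt\lambda\to\infty$. Let $x$ be the angle conjugate to $p$, and let $\phi$ be the vector of angles conjugate to $Y=(q,J)$.

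Choose a smooth function $\chi$ on $\T$, supported in $\{0<x<\pi,\ |2\sin(x/2)-1|\leq2\nu\}$ and equal to one on $\{0<x<\pi,\ |2\sin(x/2)-1|\leq\nu\}$. Its support lies in $]\pi/6,\pi/2[$. Let $\chi_K$ be its Fourier series truncated at order $K$, so that $\chi_K-\chi=\negl$. We use the integer vectors
\[ l_0=(2m+1)K\ee_q \qquad\text{and}\qquad l=iK(\ee_q+k), \quad 1\leq i\leq m,\ k\in\KK_i, \]
with weights $A_{l_0}=A$ and $A_l=1$ otherwise. The perturbation is
\begin{equation}\label{pert}
f=\tfrac12\kappa p^2+\kappa\rho^2(\cos x-1)+\mu\chi_K(x)F(\phi), \qquad F(\phi)=\sum_lA_l\cos(l\cdot\phi),
\end{equation}
where $\mu=e^{-C_1K}$. Since $\chi_KF$ is a trigonometric polynomial of degree $O(K)$ with bounded coefficients, we can fix $C_1>0$ so that $|f|_s\leq C\kappa$.

Let $Q=pq+\frac12\kappa p^2+\Psi(p)+\Psi(q)$. In the variables $\bar p=p/\rho$ and $\bar q=q/(\kappa\rho)$, the function $Q/(\kappa\rho^2)$ converges to $\bar p\bar q+\frac12\bar p^2$, with all its derivatives on compact sets, because $\beta\geq3$. So for $1/2\leq\bar q\leq2$, the function $Q(\cdot,q)$ has a non-degenerate local minimum at $\bar p=-\bar q+o(1)$. Its value $Q_0(q)$ satisfies $Q_0'(q)=\rho(-\bar q+o(1))$. We work on the energy level $h+f=H_0$, where $H_0=Q_0(\kappa\rho)+g\circ\gamma$, and we set
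\[ E(Y)=H_0-Q_0(q)-g(J), \qquad \omega(Y)=-\nabla E(Y)=(Q_0'(q),\nabla g(J)). \]
On this level $Q-Q_0=\kappa\rho^2W$, where
\[ W=1-\cos x+\frac{E(Y)-\mu\chi_K(x)F(\phi)}{\kappa\rho^2}. \]
As long as $W>0$, we solve for $p$ on the branch where $\dot x>0$ and use $x$ as the independent variable. By the Morse lemma, the equations of motion become
\begin{equation}\label{ode}
\frac{dY}{dx}=-\mu\chi_K(x)\TT\,\nabla F(\phi), \qquad \frac{d\phi}{dx}=\TT\omega(Y)+\frac{V_2}{\kappa}\ee_q, \qquad \TT=\frac{dt}{dx}=\frac{V_1}{\kappa\rho\sqrt{2W}}.
\end{equation}
Here $V_1$ and $V_2$ are smooth functions of $(\bar q,\sqrt W)\in[1/2,2]\times[0,2]$, which converge to the constant $1$ in the $C^\infty$ topology.

Let $\Sigma$ be the part of the section $x=\pi/6$ of this branch, with coordinates $(Y,\phi)$, where
\[ \mu\sqrt\lambda\leq E(Y)\leq2\mu\sqrt\lambda, \qquad \dist(J,\gamma)\leq\kappa\rho^3, \qquad 1/2\leq\bar q\leq2. \]
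On $\Sigma$ we have $|Q_0(q)-Q_0(\kappa\rho)|\leq C\kappa\rho^3$, hence $\bar q=1+o(1)$.

Fix a value $Y_0=(q_0,J_0)$ taken by $Y$ on $\Sigma$, and put
\[ \omega=\omega(Y_0), \qquad c_k=\rho^{-1}k\cdot\nabla g(J_0), \qquad y=\mu^{-1}(Y-Y_0). \]
We only consider points where $|y|$ is bounded by a fixed power of $K$. A function of $(y,\phi)$ is called negligible if it is $\negl$ together with its first derivatives. All estimates below are uniform in $Y_0$.

\begin{lemma}\label{return}
There are a constant vector $\phi_*$, a function $T$, and a trigonometric polynomial
\[ S(\phi)=\sum_lA_lM_l\sin(l\cdot\phi+\psi_l)\,K^{-1}l, \qquad M_l\geq0, \]
with the following property. If $(Y,\phi)\in\Sigma$ and $E(Y)-\mu\,\omega\cdot S(\phi)\in[\mu\sqrt\lambda,2\mu\sqrt\lambda]$, then the solution returns to $x=\pi/6$ after a time at most $K^C$, at a point $(Y^+,\phi^+)$ such that, up to negligible terms,
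\begin{equation}\label{map}
y^+=y+S(\phi), \qquad \phi^+=\phi+\phi_*+T(E^+)\,\omega, \qquad\text{where } E^+=E(Y^+).
\end{equation}
Moreover, with a constant $C$ independent of $A$:
\begin{itemize}
\item[(a)] $-E\,T'(E)\geq(C\kappa\rho)^{-1}$ for $\frac12\mu\sqrt\lambda\leq E\leq3\mu\sqrt\lambda$;
\item[(b)] $M_l\leq C\sqrt\lambda/\rho$ for all $l$, and $M_l\geq C^{-1}\sqrt\lambda/\rho$ if $l=l_0$ or if $|c_k|\leq\nu/2$;
\item[(c)] $M_l=\negl$ if $|c_k|\geq3\nu$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\TT_0(x)$ and $V_{2,0}(x)$ be the values of $\TT$ and $V_2$ for $q=q_0$ and $W=1-\cos x$.

For $\pi/6\leq x\leq\pi/2$, the function $W$ is bounded away from zero. Up to negligible terms, \eqref{ode} is then the triangular system
\[ \frac{d\phi}{dx}=\Phi'(x):=\TT_0\omega+\frac{V_{2,0}}{\kappa}\ee_q, \qquad \frac{dy}{dx}=-\chi\TT_0\nabla F(\phi). \]
Normalize $\Phi(\pi/6)=0$. By Lemma~\ref{flow}, the passage from $\pi/6$ to $\pi/2$ is the map $(y,\phi)\mapsto(y+S(\phi),\phi+\Phi(\pi/2))$ up to negligible terms, with
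\[ M_le^{\mathrm{i}\psi_l}=K\int_{\pi/6}^{\pi/2}\chi(x)\TT_0(x)e^{\mathrm{i}\,l\cdot\Phi(x)}dx. \]
For $l=iK(\ee_q+k)$, including $l_0$ with $i=2m+1$ and $k=0$, we have
\[ l\cdot\Phi'(x)=i\lambda\left(1-\frac{1-c_k}{2\sin(x/2)}+(1+|c_k|)\,o(1)\right), \qquad K\TT_0(x)=\frac{\lambda}{\rho}\cdot\frac{1+o(1)}{2\sin(x/2)}, \]
where the terms $o(1)$ tend to zero with all their derivatives. If $|c_k|\geq3\nu$, the phase has no critical point on the support of $\chi$, and repeated integration by parts gives (c). If $|c_k|<3\nu$, its second derivative is comparable to $\lambda$, and van der Corput's lemma gives the upper bound in (b). If $|c_k|\leq\nu/2$, it has exactly one critical point, which is non-degenerate and at which $\chi=1$. The stationary phase formula (\cite{Hor83}, \S7.7) then gives the lower bound in (b).

For $\pi/2\leq x\leq2\pi+\pi/6$ we have $\chi_K=\negl$. By assumption we start well inside the region $\frac12\mu\sqrt\lambda\leq E(Y)\leq3\mu\sqrt\lambda$. In this region $W\geq C^{-1}(\mu+\sin^2(x/2))$, and the first two derivatives of $W$ with respect to $(y,\phi)$ are bounded by $\mu K^C$, hence by $K^CW$. Note also that
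\begin{equation}\label{weight}
\int_0^{2\pi}(\mu+\sin^2(x/2))^{-1/2}dx\leq C\log(1/\mu)\leq CK.
\end{equation}
Let $\TT(E,x)$ be the value of $\TT$ for $q=q_0$ and $W=1-\cos x+E/(\kappa\rho^2)$. In the variables $(y,\phi)$, the system~\eqref{ode} differs from the triangular system
\[ \frac{dy}{dx}=0, \qquad \frac{d\phi}{dx}=\TT(E(Y),x)\,\omega+\frac{V_{2,0}}{\kappa}\ee_q \]
by a negligible term times the integrand of~\eqref{weight}. Lemma~\ref{flow} now shows that the solution stays in the region, and gives~\eqref{map} with
\[ T(E)=\int_{\pi/2}^{2\pi+\pi/6}\TT(E,x)\,dx. \]
The bound on the return time follows from~\eqref{weight}. Finally, put $\bar E=E/(\kappa\rho^2)$. Then $-E\,T'(E)$ is comparable to $(\kappa\rho)^{-1}\bar E\int(\bar E+1-\cos x)^{-3/2}dx$, hence to $(\kappa\rho)^{-1}$. This is (a).
\end{proof}

\subsection{Drift along a channel}\label{s34}

An admissible arc is a $C^1$ map $\tau\in[0,4\pi]\mapsto(Y,\phi)\in\Sigma$ such that
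\[ \left|\frac{dY}{d\tau}\right|\leq\frac\mu\rho, \qquad \left|\frac{d\phi}{d\tau}-\frac{\omega(Y)}{K\rho}\right|\leq K^{-2}. \]
The return map stretches such an arc by a factor of order $\lambda$. Its image contains several admissible arcs, and the next lemma says that we can select one along which $J$ has made progress in a prescribed direction.

\begin{lemma}\label{steer}
One can choose $\nu$, $A$ and $c>0$ such that the following holds, with $\Delta=c\mu\sqrt\lambda/\rho$. Let $\Gamma$ be an admissible arc on which $\dist(J,\gamma)\leq\frac12\kappa\rho^3$, let $Y_0$ be a value of $Y$ on $\Gamma$, and let $\xi\in\R^N$ with $|\xi|\leq1$. Then some subarc of $\Gamma$ is sent by the return map onto an admissible arc, and on this subarc
\begin{equation}\label{gain}
\xi\cdot(J^+-J)\geq\Delta\max\{|\xi\cdot k| \; | \; k\in\KK,\ |c_k|\leq\nu/2\}-\mu\,\negl,
\end{equation}
where the maximum of the empty set is zero.
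\end{lemma}

\begin{proof}
In this proof, implicit constants do not depend on $A$, except in the terms $o(1)$ and $\negl$. By (C3), each set $\KK_i$ contains at most one vector $k_i$ with $|c_{k_i}|<3\nu$. Let $l_i$ be the corresponding harmonic, when it exists. By Lemma~\ref{return}(c), all terms of $S$ other than those of $l_0,\dots,l_m$ are negligible. Along $\Gamma$, the phases $\vartheta_i=l_i\cdot\phi+\psi_{l_i}$ satisfy
\begin{equation}\label{speeds}
\vartheta_0'=-(2m+1)+o(1), \qquad \vartheta_i'=-i(1-c_{k_i})+o(1), \quad 1\leq i\leq m.
\end{equation}

We first find $2m+1$ admissible arcs in the image of $\Gamma$. Along $\Gamma$, the derivative of $E/(\mu\sqrt\lambda)$ is $O((\rho\sqrt\lambda)^{-1})=o(1)$. Each $K^{-1}|l_i\cdot\omega|$ is comparable to $\rho$, so Lemma~\ref{return}(b) gives
\begin{equation}\label{energy}
\frac{E(Y)-\mu\,\omega\cdot S(\phi)}{\mu\sqrt\lambda}=Aa_0\sin\vartheta_0(\tau)+O(1),
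\end{equation}
where $C^{-1}\leq a_0\leq C$ and the remainder is bounded in $C^1$. By~\eqref{speeds}, $\sin\vartheta_0$ has zeros
\[ \tau_j=\tau_0+\frac{2\pi j}{2m+1}+o(1), \qquad 0\leq j\leq2m, \]
in $[1,4\pi-1]$. If $A$ is large enough, there is an interval $U_j$, within $C/A$ of $\tau_j$, on which~\eqref{energy} runs monotonically through $[4/3,5/3]$ with a derivative of modulus at least $A/C$. On $U_j$, Lemma~\ref{return} applies and~\eqref{energy} equals $E^+/(\mu\sqrt\lambda)$ up to a negligible term. So the image of $U_j$ lies in $\Sigma$.

We parametrize this image by $\tau^+=\tau+K\rho\,T(E^+)$. By Lemma~\ref{return}(a), $|d\tau^+/d\tau|\geq A\lambda/C$, and $\tau^+$ covers an interval of length at least $\lambda/C>4\pi$. By~\eqref{map},
\[ \left|\frac{dy^+}{d\tau}\right|\leq\frac{CA\sqrt\lambda}{\rho}, \qquad \left|\frac{d\phi^+}{d\tau}-\frac{\omega}{K\rho}\frac{d\tau^+}{d\tau}\right|\leq2K^{-2}. \]
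Dividing by $|d\tau^+/d\tau|$, and using $\omega(Y^+)=\omega+\negl$, we see that any interval of length $4\pi$ in $\tau^+$ gives an admissible arc.

It remains to choose $j$. Put $a_i=iM_{l_i}\,\xi\cdot k_i$ for $1\leq i\leq m$, with $a_i=0$ if $k_i$ does not exist, and let $a_*=\max_{1\leq i\leq m}|a_i|$. Since $l_0$ has no component along $J$,
\[ \mu^{-1}\xi\cdot(J^+-J)=\sum_{i=1}^ma_i\sin\vartheta_i(\tau)+\negl. \]
Consider the numbers
\[ X_j=\sum_{i=1}^ma_i\sin\left(\vartheta_i(\tau_0)-\frac{2\pi ij}{2m+1}\right), \qquad 0\leq j\leq2m. \]
By orthogonality of the characters of $\Z/(2m+1)\Z$, their mean is zero and their mean square is $\frac12\sum_{i=1}^m a_i^2$. Hence $\max_j|X_j|\geq a_*/\sqrt2$, and $X_j\geq a_*/(3m)$ for some $j$. By~\eqref{speeds}, the phase $\vartheta_i$ on $U_j$ differs from the one appearing in $X_j$ by at most $6\pi m\nu+C/A+o(1)$. We choose $\nu$ small in terms of $m$, and then $A$ large, so that this is at most $1/(12m^2)$. Then $\sum_{i=1}^m a_i\sin\vartheta_i\geq a_*/(4m)$ on $U_j$, and~\eqref{gain} follows from the lower bound in Lemma~\ref{return}(b).
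\end{proof}

\begin{proof}[Proof of Proposition~\ref{follow}]
Let $\Gamma_0$ be the admissible arc on which $J=\gamma(0)$, $q$ is determined by $E(Y)=\frac32\mu\sqrt\lambda$, and $\phi=\tau\omega(Y)/(K\rho)$. We construct admissible arcs $\Gamma_j$ for $j\leq\Theta/\Delta$, each of which is the image of a subarc of the previous one. On $\Gamma_j$, put
\[ \xi_j=\gamma(j\Delta)-J, \qquad D_j=\max_{\Gamma_j}|\xi_j|^2. \]

Assume that $\Gamma_j$ is constructed, with $D_j\leq(\frac12\kappa\rho^3)^2$ and $(j+1)\Delta\leq\Theta$. We obtain $\Gamma_{j+1}$ from Lemma~\ref{steer}, taking for $Y_0$ and $\xi$ the values of $Y$ and $\xi_j$ at one point of $\Gamma_j$. If $|k\cdot\nabla g(\gamma)|\leq\rho_0=\nu\rho/4$ at some time in $[j\Delta,(j+1)\Delta]$, then $|c_k|\leq\nu/2$. So (C2) and~\eqref{gain} give, along the selected orbits,
\[ \xi\cdot(\xi_{j+1}-\xi_j)=\xi\cdot\big(\gamma((j+1)\Delta)-\gamma(j\Delta)\big)-\xi\cdot(J^+-J)\leq\mu\,\negl. \]
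Both $|\xi_j-\xi|$ and $|\xi_{j+1}-\xi_j|$ are at most $\mu K^C$. Expanding $|\xi_{j+1}|^2$, we get
\[ D_{j+1}\leq D_j+\mu\,\negl+\mu^2K^C=D_j+\mu\,\negl, \]
uniformly in $j$. As $D_0=0$ and $\Theta/\Delta\leq K^C/\mu$, we have $D_j=\negl$ at every step. The induction therefore continues up to $j=\lfloor\Theta/\Delta\rfloor$.

Any point of the last arc lies on a solution issued from $\Gamma_0$. This solution takes a time at most $K^C/\mu\leq e^{CK}$. During each turn, $p=O(\rho)$ and $Y$ moves by at most $\mu K^C$, so it has all the required properties.
\end{proof}

\subsection{Steepness of the examples}\label{s35}

Consider a Hamiltonian obtained from one of the three initial channels by Lemma~\ref{amplifier} and Proposition~\ref{follow}, possibly with additional variables $y$ which appear only through a term $\Psi(y)$. It has the form
\begin{equation}\label{form}
h=z+G+\sum_i\Psi_i(y_i),
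\end{equation}
in one of the following two ways.
\begin{itemize}
\item[(1)] The $y_i$ are all the coordinates other than $z$, and $G$ is a polynomial in them.
\item[(2)] We have $y_1=v-u^2$, the remaining $y_i$ are the coordinates other than $u,v,z$, and $G+uv$ is a polynomial in the $y_i$.
\end{itemize}
We take $\Psi_i(y)=y^{2\beta}\sum_{j=0}^{D-1}c_{ij}y^j$, with $D=2n^2$ and $c_{ij}\in[0,1]$.

\begin{proposition}\label{steep}
For almost every choice of the coefficients $c_{ij}$, the function~\eqref{form} is steep on $B$ with all indices equal to $12\beta+6n^2+6$.
\end{proposition}

\begin{proof}
Let $\sigma=4\beta+2n^2+2$. For $\ell=2^{-j}$ put $\eta=\ell^\sigma$. For an affine subspace $\Pi$ parallel to $\Lambda$, put
\[ Z(\Pi,\eta)=\{I\in\Pi\cap2B \; | \; |\pi_\Lambda\nabla h(I)|\leq\eta\}. \]
By Lemma~\ref{tame}, this set has at most $C$ connected components, and $h$ varies by at most $C\eta$ on each of them. The constants are uniform in the coefficients.

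We claim that almost surely, for all small $\ell$ and all $\Pi$, each $y_i$ varies by at most $\ell$ on each component of $Z(\Pi,\eta)$. Fix $i$ and all coefficients except those of $\Psi_i$, and write $h=h_0+\Psi_i(y_i)$. The affine subspaces of a given dimension form a manifold of dimension at most $(n+1)^2/4$. So there is a family of at most $C\eta^{-(n+1)^2/4}$ affine subspaces such that any $\Pi$ meeting $2B$ is sent to one of them by an isometry moving the points of $2B$ by at most $\eta$.

Suppose that the claim fails for $i$ and $\ell$. Then there are a subspace $\Pi'$ of this family, parallel to $\Lambda'$ say, a bounded number $E\in\eta\Z$, and a connected subset of $\Pi'\cap3B$ on which
\[ |\pi_{\Lambda'}\nabla h|\leq C\eta, \qquad |h-E|\leq C\eta, \]
and on which $y_i$ varies by at least $\ell/2$. On this subset, $y_i$ takes as values $D$ consecutive non-zero multiples $t_1,\dots,t_D$ of $\ell/(10D)$. A point where $y_i=t_j$ belongs to
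\[ Z_j=\{I\in\Pi'\cap3B \; | \; y_i(I)=t_j,\ \dist(\pi_{\Lambda'}\nabla h_0(I),\R\,\pi_{\Lambda'}\nabla y_i(I))\leq C\eta\}, \]
and this set does not depend on $\Psi_i$. Along a rectifiable path in $Z_j$ we have $dy_i=0$, hence $|dh_0|\leq C\eta|dI|$. By Lemma~\ref{tame}, $h_0(Z_j)$ is covered by $C$ intervals of length $C\eta$. Since $\Psi_i(t_j)=h-h_0$, each $\Psi_i(t_j)$ lies in a set of measure at most $C\eta$ determined by $\Pi'$, $E$ and $t_j$.

The linear map from the coefficients of $\Psi_i$ to $(\Psi_i(t_1),\dots,\Psi_i(t_D))$ has a determinant of modulus
\[ \prod_j|t_j|^{2\beta}\prod_{j<j'}|t_j-t_{j'}|\geq C^{-1}\ell^{(2\beta+n^2)D}. \]
The number of choices of $(\Pi',E,t_1)$ is at most $C\eta^{-(n+1)^2/4-2}\leq C\eta^{-D/2}$. The probability of failure is therefore at most
\[ C\big(\eta^{1/2}\ell^{-2\beta-n^2}\big)^D=C\ell^D, \]
and the claim follows from the Borel--Cantelli lemma.

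Now let $Z$ be a component of $Z(\Pi,\eta)$, with $\ell$ small. In case (1), $z$ also varies by at most $C\ell$ on $Z$, so $\diam Z\leq C\ell$. In case (2), $v-u^2$ and $z-uv$ vary by at most $C\ell$. So on $Z$ we have, for some constants $c_1$ and $c_2$,
\[ v=u^2+c_1+O(\ell), \qquad z=u^3+c_1u+c_2+O(\ell), \]
and the coordinates other than $u,v,z$ are constant up to $O(\ell)$. Suppose that $u$ varies by $r>0$ on $Z$. The third divided difference of four points of $Z$, with values of $u$ spaced by $r/3$, is a vector of $\Lambda$ of the form $\ee_z+O(\ell r^{-3})$. As $\partial_zh=1$ and $|\pi_\Lambda\nabla h|\leq\eta$, this forces $r^3\leq C\ell$.

In both cases we have obtained $\diam Z\leq C\eta^{1/(3\sigma)}$, and by monotonicity this holds for all small $\eta$. If $Z(I+\Lambda,\eta)$ meets all spheres centered at $I\in B$ of radius at most $\xi$, then one of its components has diameter at least $\xi/C$, and so $\eta\geq C^{-1}\xi^{3\sigma}$. Since $\partial_zh=1$, the gradient does not vanish, and Definition~\ref{defsteep} is satisfied with all indices equal to $3\sigma$.
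\end{proof}

\subsection{Proof of Theorem~\ref{instab}}\label{s36}

\begin{proof}[Proof of Theorem~\ref{instab}]
Each application of Lemma~\ref{amplifier} adds three variables and raises the width to the power $\beta$. Proposition~\ref{follow} adds two variables, and the size of its perturbation is the width raised once more to the power $\beta$. We thus obtain the following examples, in which the drift takes a time at most $e^{CK}$ and the actions remain in $\frac12B$.
\[
\begin{array}{c|c|c|c|c}
\text{initial channel} & \text{uses of Lemma~\ref{amplifier}} & \text{degrees of freedom} & |f|_s & \text{drift}\\ \hline
\text{A} & j-1 & 3j+1 & CK^{-\beta^j} & C^{-1}\\
\text{B} & j-2 & 3j & CK^{-\beta^j} & C^{-1}\\
\text{C} & j-2 & 3j-1 & Cr^{\beta^j} & r/2
\end{array}
\]
Here $j\geq1$ in the first line and $j\geq2$ in the other two. We can raise the number of degrees of freedom by adding terms $\Psi(y)$ in new actions $y$, which stay equal to zero. By Proposition~\ref{steep}, the polynomials $\Psi$ can be chosen, independently of $K$, $r$ and $s$, so that the integrable part is steep with the stated indices.

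For (i), take $j=L$, and use the second line if $3$ divides $n$ and the first line otherwise. Given $\eps$, let $K$ be the least integer for which the bound on $|f|_s$ is at most $\eps$. Then $K\leq C\eps^{-1/\beta^L}$, as required.

For (ii) with $n\geq5$, use the third line with $j=L'$ and $r=K^{-1/(a\beta^{L'})}$, and choose $K$ in the same way. Then $K\leq C\eps^{-a}$ and $r\geq C^{-1}\eps^{1/\beta^{L'}}$. For $n=4$ we have $L'=1$, and we take $h_2=h_1$ and the perturbation~\eqref{pert} with $\mu=0$ and $\rho=C^{-1}\eps^{1/\beta}$. Along the solution with $\bar q=1$ and $W=2-\cos x$, the action $p$ varies by at least $\rho/2$ in a time $O(\rho^{-\beta-1})$. This completes the proof.
\end{proof}

\appendix

\section{Paths in subanalytic sets}

The next lemma is a standard consequence of o-minimality (see \cite{DM96}, \S4). It applies to all the families of sets considered above, since polynomials, and restrictions to $B$ of functions analytic near $B$, are definable in the o-minimal structure $\R_{\mathrm{an}}$.

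\begin{lemma}\label{tame}
Let $(Z_p)$ be a family of subsets of a fixed ball of $\R^n$, definable in $\R_{\mathrm{an}}$. There is a constant $C$ such that each $Z_p$ has at most $C$ connected components, and any two points of a component are joined in it by a path made of at most $C$ arcs along which all coordinates are monotone. In particular, these paths have uniformly bounded length.
\end{lemma}

\begin{proof}
By the trivialization and triangulation theorems, the parameter set has a finite partition such that, over each piece, the sets $Z_p$ are the images of a fixed finite union of open simplices under a definable family of homeomorphisms. In such a union, two points of the same component are joined by a polygonal path with a bounded number of sides. The images of these paths form a definable family. By the monotonicity theorem and uniform finiteness, each of their coordinates has a bounded number of intervals of monotonicity.
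\end{proof}

\section{A technical estimate}

\begin{lemma}\label{flow}
Let $X$ and $X'$ be vector fields depending on a time $x$ in a compact interval. Assume that the flow $\varphi_x$ of $X$ from the initial time, and its inverse, have first and second derivatives bounded by $K^C$, and that $\int\|X'-X\|_{C^1}dx=\negl$. Then the flows of $X$ and $X'$ differ by $\negl$ in the $C^1$ norm, on the set of initial points whose $X$-orbit stays at distance at least $K^{-C}$ from the boundary of the domain.
\end{lemma}

\begin{proof}
If $\varphi'_x$ is the flow of $X'$, then $\varphi_x^{-1}\circ\varphi'_x$ is the flow of the pull-back $\varphi_x^*(X'-X)$. The integral of the $C^1$ norm of this vector field is $\negl$. By Gronwall's inequality its flow is $\negl$-close to the identity in the $C^1$ norm, and we conclude by composing with $\varphi_x$.
\end{proof}

The two triangular systems in the proof of Lemma~\ref{return} are solved by quadratures. Their flows satisfy the hypothesis of the lemma, in the second case because of~\eqref{weight}.

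\end{document}
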